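\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\GG}{\mathcal G}
\newcommand{\YY}{\mathcal Y}
\newcommand{\vt}{\vartheta}
\newcommand{\IP}[1]{\left<#1\right>}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The volume growth of gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider complete Ricci-flat four-manifolds with square integrable curvature, with no assumption on holonomy or symmetry. We prove that if the volume grows like $r^{\nu}$, then $\nu$ is one of $1,\frac43,2,3,4$. Moreover, cubic growth forces cubic curvature decay, and growth of order $\frac43$ forces a unique blowdown limit with Heisenberg symmetry. The main tool is a scale-invariant monotone energy on collapsed blowdown limits.
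\end{abstract}


\maketitle

\section{Introduction}

By a \emph{gravitational instanton} we mean a complete, connected, noncompact, nonflat Riemannian four-manifold $(M,g)$ such that
\begin{align*}
\Rc = 0, \qquad \int_M |\Rm|^2\, dV < \infty.
\end{align*}
Fix $p \in M$, let $r$ be the distance to $p$, and let $V(r)$ be the volume of $B(p,r)$. We write $f \asymp h$ if $f/h$ lies between two positive constants. A basic problem is to determine the exponents $\nu \in [1,4]$ for which $V(r) \asymp r^{\nu}$ can hold at infinity, and the geometry that each exponent imposes.

For $\nu = 4$ the end is ALE, by Bando--Kasue--Nakajima \cite{BKN}. For $\nu<4$ the end collapses, and the problem has been treated under two kinds of extra hypothesis. The first is special geometry. For hyperk\"ahler metrics, Minerbe \cite{Mi2} excluded $3<\nu<4$ under a stronger integral curvature bound, Chen--Chen \cite{ChCh} classified the ends when the curvature decays faster than quadratically, and Sun--Zhang \cite{SZ} classified them in general. Li \cite{Li} treated conformally K\"ahler metrics. The second kind of hypothesis is faster than quadratic curvature decay, pointwise or in an integral sense, as in \cite{CL, Mi1, PT}. Neither hypothesis holds in general: there are non-Hermitian instantons \cite{LS}, and instantons whose curvature decays exactly quadratically \cite{Hein}. Our first result determines the exponents with neither of them (cf.\ Theorem \ref{t:growth}).

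\begin{thm} \label{t:main1}
If a gravitational instanton satisfies $V(r) \asymp r^{\nu}$ for $r \geq 1$, then
\begin{align*}
\nu \in \left\{ 1, \tfrac43, 2, 3, 4 \right\}.
\end{align*}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item All five values are attained by hyperk\"ahler metrics (cf.\ \cite{Hein, SZ}).
\item The integral curvature bound is necessary. Hattori \cite{Ha} found complete hyperk\"ahler four-manifolds with any growth exponent in $(3,4)$.
\item With no assumption on $V$, Theorem \ref{t:growth} produces a blowdown limit with one of these five growth rates. We do not prove that $V$ itself is always comparable to a power of $r$.
\end{enumerate}
\end{rmk}

The strategy comes from the work of Gindi--Streets \cite{GS} on generalized Ricci flow. They found that first-order quantities attached to a nilpotent symmetry in dimension four obey sharp Bochner inequalities. Integrating over the orbit space gave them a scale-invariant monotone energy, and hence rigidity of blowdown limits. In our setting the radius replaces time, and the nilpotent symmetry is created by the collapse. The first-order quantities are the self-dual and anti-self-dual parts $\omega^{\pm}$ of $\nabla X$, for a Killing field $X$. The inequality they satisfy (Proposition \ref{p:bochner}) is a variant of the Israel--Robinson identities of black hole theory, in the form developed for circle-invariant instantons in \cite{AADNS}. It holds for a range of powers of $|\omega^{\pm}|$, and the first power gives a scale-invariant energy, provided that $X$ collapses at the same rate as the volume. When the symmetry is two-dimensional, we either find such an $X$ or apply the Gauss--Bonnet theorem on the orbit space.

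Our second result describes the end for two of the exponents. The model for $\nu = \frac43$ is the Heisenberg-invariant metric
\begin{align} \label{e:nil}
dr^2 + r^{\frac23}(dx^2+dy^2) + \tfrac49 r^{-\frac23}(dz - x\,dy)^2,
\end{align}
which is known in hyperk\"ahler geometry as the ALH$^*$ model.

\begin{thm} \label{t:main2}
Let $(M,g)$ be a gravitational instanton.
\begin{enumerate}
\item If $V(r) \asymp r^3$, then $|\Rm| = O(r^{-3})$.
\item If $V(r) \asymp r^{4/3}$, then every blowdown limit is a half-line with local model (\ref{e:nil}).
\end{enumerate}
In both cases $M$ has finite topological type.
\end{thm}

\begin{rmk}
The rate in (1) is attained by the Schwarzschild and Taub--NUT metrics. Thus the curvature decay usually built into the definitions of ALF and AF instantons follows from the volume growth alone.
\end{rmk}

To prove (1) we use the borderline power $|\omega^{\pm}|^{1/2}$ to bound $\nabla X$ near the vertex of a blowdown limit. The Chern--Gauss--Bonnet formula, used in the spirit of Cheeger--Tian \cite{CT}, then shows that every blowdown limit is flat. From there the decay rate follows by the method of \cite{BKN, Mi1}.

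\section{Setup and Background} \label{s:setup}

\subsection{Blowdown limits}

The orientation cover of $M$ has comparable volume growth, and our conclusions descend from it, so we assume that $M$ is oriented. The $\epsilon$-regularity theorem of \cite{CT} and elliptic estimates give
\begin{align*}
|\nabla^j \Rm| \leq C_j r^{-2-j}.
\end{align*}
Smoothing $r$ as in \cite{CG}, we fix a smooth function $\rho$ with $|\rho - r| \leq r/10$ and $|\nabla^j \rho| \leq C_j r^{1-j}$ outside a compact set.

Let $r_i \to \infty$ and $g_i = r_i^{-2} g$. After passing to a subsequence, the following standard facts hold. The first is from \cite{CC, CN}. For the others see \cite{CFG, Fu1, Fu2}, and the accounts in \cite{Lo1, Lo2, SZ}.

\begin{enumerate}
\item[(C1)] The spaces $(M, g_i, p, dV/V(r_i))$ converge in the pointed measured Gromov--Hausdorff sense to a space $(Y,o,\mm)$. This space has a well-defined dimension, and it satisfies the Bishop--Gromov inequality and the metric measure splitting theorem. We write $r = d(o,\cdot)$ and $Y^* = Y \setminus \{o\}$.

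\item[(C2)] There is $\epsilon_0>0$ such that if $x_i \to y \in Y^*$, then the pullbacks of $g_i$ to the balls of radius $\epsilon_0 r(y)$ in $T_{x_i}M$ converge smoothly to an oriented Ricci-flat ball $U$, the \emph{local model}. The pseudogroups $\Gamma_i$ of local deck transformations, which act freely, converge to a local Lie group $\GG$ of isometries, and $U/\GG = B(y,\epsilon_0 r(y))$. The Lie algebras of these groups form a locally constant sheaf $\nn$ of nilpotent algebras of Killing fields. Principal orbits have dimension $k = \dim \nn = 4 - \dim Y$.

\item[(C3)] There is a locally constant section $\Xi$ of $\Lambda^k \nn$, defined up to sign, such that $\mm = |\Xi|\, \mathcal H^{4-k}$. Here $|\Xi|$ is the pointwise length of $\Xi$ as a $k$-vector field.

\item[(C4)] The quotients by $\GG$ of the oriented frame bundles of the local models form an $SO(4)$-manifold $\YY$ with $\YY/SO(4) = Y^*$. Over compact subsets, and for large $i$, the frame bundle of $(M,g_i)$ fibers equivariantly over $\YY$ with connected fibers. In the local models these fibrations converge smoothly to the quotient map.
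\end{enumerate}

We call $Y$, together with these data, a \emph{blowdown limit} of \emph{rank} $k$. Since $Y$ is unbounded, $k \leq 3$. The \emph{maximal rank} is the largest rank of a blowdown limit of $M$.

A tensor on $Y^*$ means an invariant tensor on the local models. Unless stated otherwise, $\nabla$, $\Delta$ and $\Rm$ refer to the four-dimensional metric. By (C4), on compact sets every smooth tensor on $Y^*$ is a smooth limit of tensors on $M$. In particular $\int \dv Z \, d\mm = 0$ for compactly supported vector fields $Z$ on $Y^*$. The functions $\rho/r_i$ subconverge to a smooth function on $Y^*$, again denoted $\rho$. We set
\begin{align*}
B_{\tau} = \{r<\tau\}, \qquad A_{\tau} = \{\tau \leq r \leq 2\tau\}, \qquad \vt(\tau) = \tau^{-4}\mm(B_{\tau}).
\end{align*}
The function $\vt$ is nonincreasing and $\vt(1)=1$. We also fix cutoffs $\chi_{\tau} = \chi(\rho/\tau)$, nondecreasing in $\tau$, which equal $1$ on $B_{\tau}$ and vanish outside $B_{2\tau}$.

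At each point we give $\nn$, and hence its exterior powers, the scale-invariant norm
\begin{align*}
\|X\|^2 = r^{-2}|X|^2 + |\nabla X|^2.
\end{align*}
Killing fields satisfy $\nabla^2 X = \Rm * X$, so
\begin{align} \label{e:harnack}
\left| \nabla \log \|X\| \right| \leq C r^{-1}.
\end{align}
Dividing distances by $\tau$ and the measure by $\mm(B_{\tau})$ gives another blowdown limit $Y_{\tau}$, for which the section in (C3) is $\Xi/\vt(\tau)$.

\subsection{Basic properties}

\begin{prop} \label{p:compact}
A sequence $Y_j$ of blowdown limits of rank $k$ subconverges, together with its local models, to a blowdown limit $Y$ of rank at least $k$. If $Y$ has rank $k$, then $\YY_j \to \YY$ smoothly and equivariantly on compact sets, $\nn_j \to \nn$, and $\Xi_j \to \pm\Xi$. Consequently, on limits of maximal rank,
\begin{align} \label{e:Xi}
\|\Xi\| \asymp \vt(r).
\end{align}
\end{prop}

\begin{proof}
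Subconvergence follows by a diagonal argument. Orthonormal bases of $\nn_j$ subconverge to orthonormal elements of $\nn$, so the rank cannot drop, and $\nn_j \to \nn$ if it is unchanged. Locally, the lift of a Killing field $X$ to the frame bundle has length comparable to $\|X\|$. Hence the manifolds $\YY_j$ have locally uniform bounds on the curvature and its derivatives. If the ranks agree they do not collapse, so they converge smoothly, and the convergence can be made equivariant because nearby actions of a compact group are conjugate. Then $\Xi_j \to \pm \Xi$ by (C3) and the convergence of the measures. It follows that $\|\Xi\| \asymp 1$ on $\{r=1\}$, uniformly over limits of maximal rank. Applying this to $Y_{\tau}$ gives (\ref{e:Xi}).
\end{proof}

In particular the \emph{tangent cones} of $Y$ at $o$ and at infinity, that is, the limits of $Y_{\tau_j}$ as $\tau_j \to 0$ or $\tau_j \to \infty$, are blowdown limits of $M$.

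\begin{prop} \label{p:isotropy}
An element of $\GG$ which fixes a point also fixes a nonzero tangent vector there. If $Y$ has rank one, then the Killing field $X = \Xi$ satisfies $|X| \geq c\, r\vt(r)$ with $c>0$.
\end{prop}

\begin{proof}
A nondegenerate fixed point would persist for the approximating elements of $\Gamma_i$, which act freely. This proves the first claim.

Let the rank be one, and suppose that $X$ vanishes at $q \in U$. Then the orbit of $q$ is discrete. So for a small fixed $\epsilon$, the elements of $\Gamma_i$ which move $q$ by at most $\epsilon$ move it by $o(1)$. For large $i$ they form a nontrivial finite group, which fixes the center of mass of the orbit of $q$. This is impossible, so $X$ has no zeros.

Now let $q$ be the center of the local model at $y$, and let $s = \epsilon_0 r(y)/10$. Lift a point $y' \in B(y,s)$ to $B(q,s)$ and flow it by $X$ for times $|t| \leq s/|X|(y)$. The resulting arc lies in $B(q,2s)$ and has length $2s|X|(y')/|X|(y)$. It is embedded, since the center of mass of a closed orbit would be a zero of $X$. The coarea formula and (C3) give
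\begin{align*}
C s^4 \geq \operatorname{vol} B(q,2s) \geq \frac{2s}{|X|(y)}\, \mm(B(y,s)).
\end{align*}
By Bishop--Gromov $\mm(B(y,s)) \geq c\,\mm(B_{r(y)})$, and the estimate follows.
\end{proof}

\begin{prop} \label{p:connected}
If $Y^*$ is disconnected, then $\mathbb R$ with a multiple of Lebesgue measure is a tangent cone at $o$. If the maximal rank is at most two, there is $T$ such that in every blowdown limit any two points of $A_{\tau}$ are joined in $\{\tau/T \leq r \leq T\tau\}$ by a path of length at most $T\tau$.
\end{prop}

\begin{proof}
If $Y^*$ is disconnected, then $Y$ is a wedge of two nontrivial length spaces at $o$. A tangent cone at $o$ is then a wedge of two unbounded spaces. It contains a line and has a cut point, so it is $\mathbb R$ by the splitting theorem. This limit has rank three. Hence if the maximal rank is at most two, every $Y^*$ is connected. The uniform statement follows by contradiction from Proposition \ref{p:compact}, since a path in a limit can be approximated by broken geodesics.
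\end{proof}

\section{Monotonicity and volume growth} \label{s:growth}

\subsection{The Laplacian of \texorpdfstring{$|\omega^{\pm}|$}{omega}}

Let $X$ be a nowhere vanishing Killing field on an oriented Ricci-flat four-manifold. Let $\omega^{\pm}$ be the self-dual and anti-self-dual parts of $\nabla_i X_j$, and set
\begin{align*}
\lambda = |X|^2, \qquad \theta^{\pm}_k = 4\omega^{\pm}_{kl}X^l, \qquad P^{\pm} f = \lambda^{-1}\Delta f - \lambda^{-2}\IP{\theta^{\pm}, df}.
\end{align*}
We use full tensor norms. Note that $|\omega^{\pm}|$ and $P^{\pm}$ do not depend on the sign of $X$.

\begin{prop} \label{p:bochner}
The operators $P^+$ and $P^-$ are formal adjoints. Furthermore
\begin{align} \label{e:p2}
P^{\pm}|\omega^{\pm}|^2 = \tfrac12 |W^{\pm}|^2,
\end{align}
and for $\epsilon \geq 0$ and $0<\alpha \leq 2$ the function $f = (|\omega^{\pm}|^2+\epsilon)^{1/2}$ satisfies, wherever it is positive,
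\begin{align} \label{e:palpha}
P^{\pm} f^{\alpha} \geq \frac{\alpha(2\alpha-1)}{12}\, f^{\alpha-2}|W^{\pm}|^2.
\end{align}
\end{prop}

\begin{proof}
Two-forms $\xi,\eta$ of the same duality satisfy
\begin{align} \label{e:alg}
\xi_{kl}X^l\,\eta_{km}X^m = \tfrac14 \lambda \IP{\xi,\eta}.
\end{align}
Fix a sign and write $\omega, \theta, W, P$ for the corresponding objects. With a suitable sign convention for the curvature, the Killing equation gives $\nabla_k\omega_{ij} = W_{ijkl}X^l$. Hence $|\nabla\omega|^2 = \frac14\lambda|W|^2$ by (\ref{e:alg}).

Since $W$ is trace-free, $\dv\theta = 4|\omega|^2 = \lambda^{-1}|\theta|^2$. Also $d\lambda = \frac12(\theta^++\theta^-)$. So $\psi = \frac12(\theta^+-\theta^-)$ satisfies $\dv\psi = 2\lambda^{-1}\IP{\psi,d\lambda}$, that is, $\dv(\lambda^{-2}\psi)=0$. The first claim now follows from
\begin{align*}
P^{\pm}f = \dv(\lambda^{-1}df) \mp \IP{\lambda^{-2}\psi, df}.
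\end{align*}

Let $\xi_{ij} = W_{ijkl}\omega_{kl}$. Since $W$ is divergence-free, $\Delta\omega = \xi$. Moreover $\frac12\nabla_k|\omega|^2 = \xi_{kl}X^l$. Using (\ref{e:alg}) we obtain
\begin{align*}
\tfrac12\Delta|\omega|^2 = |\nabla\omega|^2 + \IP{\xi,\omega}, \qquad \tfrac12\IP{\theta, d|\omega|^2} = \lambda\IP{\xi,\omega},
\end{align*}
which gives (\ref{e:p2}). As $W$ is a symmetric trace-free endomorphism of a three-dimensional space, $|\xi|^2 \leq \frac23|W|^2|\omega|^2$. Therefore $|df|^2 = \frac14\lambda f^{-2}|\xi|^2 \leq \frac23|\nabla\omega|^2$. Inserting this in
\begin{align*}
Pf^{\alpha} = \alpha\lambda^{-1}f^{\alpha-2}\left( |\nabla\omega|^2 - (2-\alpha)|df|^2 \right)
\end{align*}
yields (\ref{e:palpha}).
\end{proof}

\subsection{Monotone energy} \label{ss:energy}

In this subsection and the next we assume that the maximal rank is one or two, and that there is $T_0>1$ such that
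\begin{align} \label{e:decay}
\vt(T_0\tau) \leq \tfrac12\vt(\tau) \quad \text{for all } \tau>0 \text{ and all blowdown limits.}
\end{align}
By Proposition \ref{p:connected}, each $Y^*$ is connected and has exactly two ends, one at $o$ and one at infinity.

\begin{defn} \label{d:energy}
Let $X$ be a nowhere vanishing section of $\nn$, defined up to sign near an end of $Y^*$. For $A_{\tau}$ in its domain, let
\begin{align*}
\mathcal I(\tau) = \int_{A_{\tau}} \left( |\omega^+|\,P^-\chi_{\tau} + |\omega^-|\,P^+\chi_{\tau} \right) d\mm.
\end{align*}
We call $X$ \emph{adapted} if $r^{-1}|X| \asymp \|X\| \asymp \vt(r)$ near this end.
\end{defn}

The energy is scale invariant: $\mathcal I(\tau)$ equals the energy at scale $1$ of the field $X/\vt(\tau)$ on $Y_{\tau}$. We will use repeatedly that
\begin{align} \label{e:Pchi}
|P^{\pm}\chi_{\tau}| \leq C\left( \tau^{-2}|X|^{-2} + \tau^{-1}|X|^{-3}|\nabla X| \right).
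\end{align}

\begin{prop} \label{p:energy}
The function $\mathcal I$ is nondecreasing. If the end at infinity carries an adapted field, then every tangent cone of $Y$ at infinity is flat and satisfies $\mm(B_r) \asymp r^3$.
\end{prop}

\begin{proof}
Let $\tau<\tau'$. Multiply (\ref{e:palpha}), with $\alpha=1$, by $\chi_{\tau'}-\chi_{\tau}$. Integrating by parts and letting $\epsilon \to 0$ gives
\begin{align*}
\mathcal I(\tau') - \mathcal I(\tau) \geq \frac1{12}\int (\chi_{\tau'}-\chi_{\tau})\, \frac{|W^+|^2+|W^-|^2}{\|X\|}\, d\mm.
\end{align*}
If $X$ is adapted, then on $A_{\tau}$ we have $|\omega^{\pm}| \leq C\vt(\tau)$ and $|P^{\pm}\chi_{\tau}| \leq C\tau^{-4}\vt(\tau)^{-2}$, while $\mm(A_{\tau}) \leq C\tau^4\vt(\tau)$. Thus $\mathcal I$ is bounded, and for large $r_0$,
\begin{align*}
\int_{\{r>r_0\}} \frac{r^4|\Rm|^2}{\mm(B_r)}\, d\mm < \infty.
\end{align*}
This integral is scale invariant, so any limit $Y'$ of $Y_{\tau_j}$ with $\tau_j \to \infty$ is flat.

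The fields $X/\vt(\tau_j)$ subconverge to a field $X'$ with $r^{-1}|X'| \asymp \|X'\| \asymp \vt'(r)$ on all of $Y' \setminus \{o\}$, where $\vt'$ is the volume ratio of $Y'$. By flatness $\nabla X'$ is parallel, and by (\ref{e:decay}) it tends to zero at infinity. Hence $|X'|$ is constant and $\vt'(r) \asymp r^{-1}$.
\end{proof}

\subsection{Limits of rank two}

Let $Y$ have rank two, so that $\nn$ is abelian. We first describe $Y^*$ locally, using Proposition \ref{p:isotropy}.

Where $\nn$ acts locally freely, $Y^*$ is a two-dimensional orbifold. An isotropy element which rotates the horizontal plane nontrivially acts on the vertical plane by a rotation with a fixed vector, hence trivially. So $\nn$ has no monodromy around cone points.

A point where some nonzero $X_0 \in \nn$ vanishes is called an \emph{axis point}. The isotropy group cannot contain a maximal torus of $SO(4)$, so $X_0$ is unique up to scale. Its zero set is a surface, and the local quotient by $\nn$ is a half-plane. Near an axis point, $Y^*$ is this half-plane or its quotient by a reflection.

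A \emph{mirror point} is a point at which some isotropy element reverses the orientation of the local quotient by $\nn$. Thus $Y^*$ is a topological surface whose boundary consists of the axis and mirror points. Since the rank is maximal, Proposition \ref{p:compact} shows that this structure is stable under limits.

Choosing regular values of $\rho$ in limits, we also obtain from Proposition \ref{p:compact} a number $N$ with the following property. Each interval $[\tau,2\tau]$ contains a regular value $s$ for which the \emph{cut} $\{\rho=s\} \subset Y^*$ consists of at most $N$ arcs and circles, with total length at most $N\tau$ and total absolute geodesic curvature at most $N$. Cuts avoid cone points and corners, and they meet the boundary orthogonally.

\begin{prop} \label{p:ends}
Each end of $Y^*$ has a neighborhood $E$ of one of the following types.
\begin{enumerate}
\item (Free type.) $E$ contains no axis points.
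\item (Axial type.) $E$ is homeomorphic to $(0,\infty)\times[0,1]$. One side consists of axis points and has no mirror points. The other side is of the same kind, or consists of mirror points and has no axis points.
\end{enumerate}
\end{prop}

\begin{proof}
We start with a standard observation (cf.\ \cite{SS}): a closed immersed hypersurface in $M$ has even intersection number with every loop. Otherwise it would define a connected double cover which is trivial outside a compact set. This cover has at least two ends, so it splits off a line. It is then flat, contrary to assumption.

Consider a closed curve in the interior of $Y^*$, or a compact arc meeting $\partial Y^*$ orthogonally at its endpoints, which avoids the cone points and corners. Its preimage in $\YY$ is a closed invariant hypersurface, which by (C4) determines a closed hypersurface in $M$. The same holds for a compact component of the mirror locus. Loops lift to $M$, because all the fibers involved are connected. Hence every such curve or arc has even intersection number with every loop in $Y^*$. Also the mirror locus has no compact component. Indeed, a short path in a local model from a point to its reflection closes up to a loop which crosses the mirror once.

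Let $D$ be the region between two cuts and let $S$ be the union of these cuts. Classes in $H^1(D,S;\mathbb Z_2)$ are dual to unions of curves and arcs as above, so they vanish in $H^1(D;\mathbb Z_2)$. Therefore $H^1(D;\mathbb Z_2)$ injects into $H^1(S;\mathbb Z_2)$, which has dimension at most $2N$. Exhausting $Y^*$, we find that $H_1(Y^*;\mathbb Z_2)$ has dimension at most $2N$. In particular there are finitely many boundary circles.

A noncompact component of the boundary, or of the mirror locus, meets all cuts near one of the two ends. So there are finitely many of these too. Thus $Y^*$ is a compact surface with two points removed, and its mirror locus has finitely many components. If the removed point is interior, the end is free. If it lies on the boundary, the end is a half-strip, each side of which is eventually contained in the mirror locus or disjoint from it. The result follows.
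\end{proof}

\begin{prop} \label{p:free}
If the end at infinity is free, then every tangent cone of $Y$ at infinity satisfies $\mm(B_r) \asymp r^2$.
\end{prop}

\begin{proof}
On the end, the metric is given by the base metric, a fiber metric $G$, and a connection with curvature $F$. Let $K$ be the Gauss curvature of the base and let $h = \log|\Xi|$. The trace of the horizontal part of $\Rc=0$ is (cf.\ \cite{GS, Lo2})
\begin{align*}
2K - \Delta_Y h = \tfrac14|DG|^2 + \tfrac12|F|^2,
\end{align*}
where $\Delta_Y$ is the Laplacian of the base. Tangent cones at infinity have no axis points, so $|dh| \leq C/r$ by Proposition \ref{p:compact}.

Integrate over the region $D$ between two cuts. Mirrors are geodesic, and the normal derivative of $h$ vanishes along them. Each component of $D$ meets a cut, so the orbifold Euler characteristic of $D$ is at most $2N$. The boundary terms along the cuts are bounded. The Gauss--Bonnet theorem therefore gives
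\begin{align*}
\int_{\{r>r_0\}} \left( |DG|^2+|F|^2 \right) d\mathcal H^2 < \infty.
\end{align*}
This integral is scale invariant, so $DG$ and $F$ vanish on each tangent cone at infinity. There $\nn$ consists of parallel fields, so $\|\Xi\|$ is a constant multiple of $r^{-2}$. Now apply (\ref{e:Xi}).
\end{proof}

\begin{prop} \label{p:axial}
An end of axial type carries an adapted field.
\end{prop}

\begin{proof}
The isotropy group of a principal point acts on $\nn$ by rotations. Near an axis it also preserves a line, so it acts by $\pm1$. Since $E$ is simply connected and cone points have no monodromy, we may identify $\nn$ over $E$ with a fixed plane, up to sign. If one side is a mirror, it acts on this plane by a fixed reflection $\sigma$, which preserves the norm at mirror points. In that case the field we choose must be an eigenvector of $\sigma$.

Let $X_0 \neq 0$ vanish along an axis side. There $\nabla^2X_0=0$, so $\|X_0\| = |\nabla X_0|$ is constant along this side. By (\ref{e:harnack}) and Proposition \ref{p:connected}, after shrinking $E$ we have $\|X_0\| \asymp 1$ on $E$. If the second side is an axis, the same holds for the field vanishing along it.

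Choose $X_1$ with $X_0\wedge X_1 = \Xi$, and points $y_j \in E$ with $r(y_j)=2^j$. Let $c_j$ minimize $c \mapsto \|X_1+cX_0\|$ at $y_j$. By (\ref{e:Xi}) the minimum is
\begin{align*}
\|\Xi\|/\|X_0\| \asymp \vt(2^j).
\end{align*}
Comparing the norms at $y_j$ and $y_{j+1}$ gives $|c_{j+1}-c_j| \leq C\vt(2^j)$. We sum these inequalities using (\ref{e:decay}).

At the end at infinity, $c_j$ converges to some $c$ with $|c-c_j| \leq C\vt(2^j)$. Hence $X = X_1+cX_0$ satisfies $\|X\| \asymp \vt(r)$. Its multiples are the only fields whose norm tends to zero, so it is an eigenvector of $\sigma$.

At the end at $o$, we have $\vt(2^j) \to \infty$ and $|c_j| \leq C\vt(2^j)$ as $j \to -\infty$. Hence every $X \notin \mathbb RX_0$ satisfies $\|X\| \asymp \vt(r)$. So $\sigma$ preserves $\mathbb RX_0$, and we take $X$ to be a complementary eigenvector. If there is no mirror, any $X \notin \mathbb R X_0$ will do.

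It remains to bound $|X|$ from below. Suppose that $|X|/(r\vt) \to 0$ along a sequence of points going out the end. After rescaling, $X/\vt$ subconverges to a nonzero Killing field with a zero, which is an axis point of the limit. By Proposition \ref{p:compact} this point is a limit of axis points of $E$, which we may assume to lie on one side. Let $X_0'$ be the field vanishing on that side. The limits of $X/\vt$ and $X_0'$ are proportional, so $\|X\wedge X_0'\|/\vt \to 0$ along the sequence. But $\|X_0'\| \asymp 1$, so $X_0'$ is not a multiple of $X$. Thus $X\wedge X_0'$ is a fixed nonzero multiple of $\Xi$, which contradicts (\ref{e:Xi}).
\end{proof}

\subsection{Limits of rank three}

We now drop the assumptions of \S\ref{ss:energy}. The following is the classical integration of the Bianchi I and II equations.

\begin{prop} \label{p:rank3}
Let $Y$ have rank three. On each unbounded component of $Y^*$, the density $v=|\Xi|$ is comparable at infinity to $1$, $r^{1/3}$, or $r$. In the second case the local model is (\ref{e:nil}), with $r$ replaced by $r+r_0$ for some $r_0 \geq 0$.
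\end{prop}

\begin{proof}
The component is isometric to $(0,\infty)$, and the local model is $dr^2+G_r$, with $G_r$ left-invariant on a nilpotent group. The shape operator $L$ of the orbits satisfies $\tr L = v'/v$ and
\begin{align*}
(vL)' = v\Rc_G, \qquad \dv_G L = 0, \qquad (\tr L)^2-|L|^2 = R_G.
\end{align*}
In particular $v''=R_Gv$. If the group is abelian, then $v$ is affine and we are done.

Otherwise there is an orthonormal frame with $e_3$ central and $[e_1,e_2]=\mu e_3$, and $\Rc_G = \frac12\mu^2\operatorname{diag}(-1,-1,1)$. Here $\mu=c^2/v$, where $c$ is the length of a suitable fixed central element. The equation $\dv_GL=0$ says that $e_3$ is an eigenvector of $L$, and its eigenvalue is $c'/c$. Let $ds=dr/v$. Since $v$ is concave, $s \to \infty$ as $r \to \infty$. The first equation gives
\begin{align*}
(\log c)_{ss} = \tfrac12c^4, \qquad (\log v)_{ss} = -\tfrac12c^4.
\end{align*}
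Up to translation in $s$, the solutions for $c$ which exist for all large $s$ are $c^{-2} = \sinh(\kappa s)/\kappa$ with $\kappa \geq 0$, read as $c^{-2}=s$ when $\kappa=0$. So $w=(\log c)_s$ satisfies $4w^2=\kappa^2+c^4$ and tends to $-\kappa/2$. Also $v' = (\log v)_s = m-w$ for a constant $m$. The block of $vL$ on $e_3^{\perp}$ has trace $m-2w$, so the last equation gives
\begin{align*}
-\tfrac12c^4 \leq (m-w)^2 - w^2 - \tfrac12(m-2w)^2 = \tfrac12 m^2 - 2w^2.
\end{align*}
Thus $m^2 \geq \kappa^2$, with equality only if the block is a multiple of the identity.

Now $v' \to m+\kappa/2$, and this limit is nonnegative because $v>0$. If it is positive, then $v \asymp r$. If it is zero, then $m=\kappa=0$. In that case $c=s^{-1/2}$, the density $v$ is proportional to $s^{1/2}$, and $r+r_0$ is proportional to $s^{3/2}$. Since the block is a multiple of the identity, the metric is (\ref{e:nil}).
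\end{proof}

\subsection{The possible growth rates}

\begin{thm} \label{t:growth}
Every gravitational instanton has a blowdown limit such that $\mm(B_r) \asymp r^{\nu}$ for $r \geq 1$, where $\nu \in \{1,\frac43,2,3,4\}$.
\end{thm}

\begin{proof}
Suppose that for every $j$ some blowdown limit has $\vt(j) \geq \frac12$. A limit of these has $\frac12 \leq \vt \leq 1$ on $[1,\infty)$, and we take $\nu=4$. So we may assume (\ref{e:decay}). Then no limit has rank zero, since otherwise $M$ would have Euclidean volume growth and $\vt$ would be constant.

If some limit has rank three, then outside a bounded set it is a finite union of half-lines, and Proposition \ref{p:rank3} gives $\nu \in \{1,\frac43,2\}$.

If the maximal rank is two, take a limit of rank two. When its end at infinity is free, Proposition \ref{p:free} gives $\nu=2$. When this end is axial, Propositions \ref{p:axial} and \ref{p:energy} give $\nu=3$.

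If the maximal rank is one, then $X=\Xi$ is adapted by (\ref{e:Xi}) and Proposition \ref{p:isotropy}. Proposition \ref{p:energy} then gives $\nu=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main1}]
If $V(r) \asymp r^{\nu}$, then $\mm(B_r) \asymp r^{\nu}$ on every blowdown limit. Now apply Theorem \ref{t:growth}.
\end{proof}

\section{Asymptotic geometry} \label{s:asymp}

\subsection{Rigidity from the vertex}

In this subsection we assume $V(r) \asymp r^3$. Then $\vt(r) \asymp r^{-1}$ uniformly on all blowdown limits, so (\ref{e:decay}) holds. By Proposition \ref{p:rank3}, every limit has rank one or two.

\begin{prop} \label{p:CGB}
Let $X$ be a nowhere vanishing section of $\nn$, defined up to sign near $A_{\tau}$, and let $e=X/|X|$. Then
\begin{align*}
\int_{\{r>2\tau\}}|\Rm|^2\,d\mm \leq \frac{C}{\tau}\int_{A_{\tau}}\left( |\Rm||\nabla e| + |\nabla e|^3 \right)d\mm.
\end{align*}
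\end{prop}

\begin{proof}
The Euler form of a Ricci-flat four-manifold is $c_0|\Rm|^2dV$ with $c_0>0$. Chern \cite{Chern} constructed a three-form $\Pi$ on the unit tangent bundle whose differential is the pullback of the Euler form. For a compact domain $\Omega$ with outer normal $n$,
\begin{align*}
c_0\int_{\Omega}|\Rm|^2dV - \int_{\partial\Omega}n^*\Pi
\end{align*}
is the Euler characteristic of $\Omega$. For a unit vector field $e$, the form $e^*\Pi$ is even in $e$ and is bounded by $C(|\Rm||\nabla e|+|\nabla e|^3)$.

Let $Y$ be the limit of $(M,g_i)$. By (C4), $e\otimes e$ is a smooth limit of symmetric tensors on $M$. Their top eigenspaces give $g_i$-unit fields $e_i \to e$, defined up to sign. Let $s \in (1.2\tau,1.7\tau)$ be a regular value of $\rho$ on $Y^*$, and let $\Omega_i=\{\rho \leq sr_i\} \subset M$. Since $X\rho=0$, the field $e_i$ is nowhere normal to $\partial\Omega_i$ for large $i$. On the double cover of $\partial\Omega_i$ where $e_i$ is single-valued, it is therefore homotopic to $n$ through unit fields. The Euler form vanishes on a three-manifold, so Stokes' theorem shows that $e_i^*\Pi$ and $n^*\Pi$ have the same integral. Thus
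\begin{align*}
c_0\int_{\Omega_i}|\Rm|^2dV - \int_{\partial\Omega_i}e_i^*\Pi \in \mathbb Z.
\end{align*}
The boundary integral is $O(V(r_i)/r_i^4)$, which tends to zero. So these integers converge to $c_0\int_M|\Rm|^2dV$, and are eventually equal to it. Hence for large $i$,
\begin{align*}
c_0\int_{M\setminus\Omega_i}|\Rm|^2dV = -\int_{\partial\Omega_i}e_i^*\Pi.
\end{align*}
Divide by $V(r_i)/r_i^4$ and take the lower limit as $i \to \infty$. Almost every $s$ is a regular value, so integrating in $s$, with Fatou's lemma and the coarea formula, gives the result.
\end{proof}

\begin{prop} \label{p:removal}
Let $X$ be a section of $\nn$, defined up to sign near $o$, with $|X| \geq c>0$. Suppose that $|\nabla X| \leq C\tau_j^{-5/4}$ on $A_{\tau_j}$ for some sequence $\tau_j \to 0$. Then $Y^*$ is flat.
\end{prop}

\begin{proof}
We first bound $\nabla X$. Fix a small $\delta>0$, let $u=|\omega^{\pm}|^{1/2}$, and choose $\Lambda>\max_{A_{\delta}}u$. Let $\varphi$ be a smooth function which vanishes on $(-\infty,\Lambda]$ and satisfies $0<\varphi' \leq 1$ and $\varphi''>0$ on $(\Lambda,\infty)$. Set $f=\varphi(u)$ on $B_{\delta}\setminus\{o\}$ and extend it by zero. By (\ref{e:palpha}) with $\alpha=\frac12$,
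\begin{align*}
P^{\pm}f \geq \lambda^{-1}\varphi''(u)|du|^2 \geq 0 \quad \text{on } \{f>0\}.
\end{align*}
On the other hand, (\ref{e:Pchi}) gives
\begin{align*}
\int(1-\chi_{\tau_j})P^{\pm}f\,d\mm = -\int fP^{\mp}\chi_{\tau_j}\,d\mm \leq C\tau_j^{-\frac58}\,\tau_j^{-\frac94}\,\tau_j^3 = C\tau_j^{\frac18} \to 0.
\end{align*}
So $du=0$ wherever $f>0$, and $f$ is locally constant. Since $Y^*$ is connected, $f=0$. Thus $|\nabla X| \leq C$ near $o$.

Now $|P^{\pm}\chi_{\tau}| \leq C\tau^{-2}$ for all small $\tau$. Integrating (\ref{e:p2}) against $\chi_{\delta}-\chi_{\tau}$ and letting $\tau \to 0$ shows that $\int_{B_{\delta}}|\Rm|^2d\mm<\infty$. As $\nabla e$ is bounded, Proposition \ref{p:CGB} and the Cauchy--Schwarz inequality give
\begin{align*}
\int_{\{r>2\tau\}}|\Rm|^2\,d\mm \leq C\tau^{-1}\left(\tau^{\frac32}+\tau^3\right).
\end{align*}
Letting $\tau \to 0$ finishes the proof.
\end{proof}

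\begin{prop} \label{p:flat}
Every blowdown limit is flat. Equivalently, $r^2|\Rm| \to 0$ on $M$.
\end{prop}

\begin{proof}
First let $Y$ have rank two. If its end at $o$ were free, a tangent cone at $o$ would have no axis points. Proposition \ref{p:free} would then produce a blowdown limit with quadratic growth, which is impossible. So this end is axial. Proposition \ref{p:axial} gives a field with $|X| \asymp 1$ and $|\nabla X| \leq C/r$ near $o$, and Proposition \ref{p:removal} applies.

Next let $Y$ have rank one, and take $X=\Xi$. Proposition \ref{p:isotropy} gives $|X| \geq c$. Suppose that some tangent cone $\lim Y_{\tau_j}$ at $o$ has rank one. Then $\|X\| \leq C\vt(\tau_j) \leq C/\tau_j$ on $A_{\tau_j}$ by Proposition \ref{p:compact}, and Proposition \ref{p:removal} applies.

Otherwise all tangent cones at $o$ have rank two, so they are flat by the first case. Then $r^2|\Rm| \to 0$ at $o$, and $|\nabla^2X| \leq |X|/(16r^2)$ near $o$. Along a minimizing geodesic from $o$, the function $f=|X|+4r|\nabla X|$ therefore satisfies $-rf' \leq f/4$. So $\|X\| \leq Cr^{-5/4}$ along this geodesic. By (\ref{e:harnack}) and Proposition \ref{p:connected} the same bound holds everywhere near $o$, and Proposition \ref{p:removal} applies once more.
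\end{proof}

\subsection{Convergence results}

\begin{proof}[Proof of Theorem \ref{t:main2} (1)]
Let $u=|W^{\pm}|^{1/3}$. The Weitzenb\"ock formula and the refined Kato inequality $|\nabla W^{\pm}|^2 \geq \frac53|\nabla|W^{\pm}||^2$ (cf.\ \cite{BKN, GL}) give $\Delta u \geq -Cu^4$ in the sense of distributions. By Proposition \ref{p:flat}, $u=o(r^{-2/3})$.

By Li--Yau \cite{LY}, $M$ has a positive Green's function with
\begin{align*}
\mathsf G(x,y) \leq C\int_{d(x,y)}^{\infty}\frac{t\,dt}{\operatorname{vol}B(x,t)}.
\end{align*}
Write $\bar r=1+r$. For $t \geq \bar r(x)/2$ we have $\operatorname{vol}B(x,t) \geq ct^3$. So $\mathsf G(x,y) \leq C/d(x,y)$ for $y$ outside $B(x,\bar r(x)/2)$, and by Fubini's theorem the integral of $\mathsf G(x,\cdot)$ over this ball is at most $C\bar r(x)^2$. Summing over dyadic annuli, we find that the Green's operator satisfies
\begin{align} \label{e:green}
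\mathsf G\left(\bar r^{-2-\beta}\right) \leq C_{\beta}\,\bar r^{-\min(\beta,1)} \qquad \text{for } \beta>0,\ \beta \neq 1.
\end{align}
The maximum principle gives $u \leq C\mathsf G(u^4)$. Since $u^3=o(r^{-2})$, for every $\eta>0$ we obtain
\begin{align*}
u \leq C_{\eta}\,\bar r^{-1} + \eta\,\mathsf G(\bar r^{-2}u).
\end{align*}
By (\ref{e:green}), for small $\eta$ the positive operator $f \mapsto \eta\,\mathsf G(\bar r^{-2}f)$ is a contraction in the norm $\sup\bar r^{\beta}|f|$, for both $\beta=\frac23$ and $\beta=\frac56$. Iterate the inequality. The remainder tends to zero in the first norm, and the resulting series converges in the second. Hence $u=O(r^{-5/6})$. Then $u^4=O(r^{-10/3})$, and (\ref{e:green}) gives $u=O(r^{-1})$. Thus $|\Rm|=O(r^{-3})$.

Finally, a complete manifold whose sectional curvature is at least $-C\bar r^{-3}$ has finite topological type, by Abresch \cite{Ab}.
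\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2} (2)]
Every blowdown limit satisfies $\mm(B_r) \asymp r^{4/3}$ for all $r>0$. The proof of Theorem \ref{t:growth} therefore shows that some limit has rank three. For any such limit, $Y^*$ is connected by Proposition \ref{p:connected}, so $Y=[0,\infty)$. By Proposition \ref{p:rank3} its local model is (\ref{e:nil}), since the growth at $o$ forces $r_0=0$. It remains to show that all limits have rank three.

Let $S_r \subset M$ be the distance sphere and let $\delta(r)=r^{-1}\diam S_r$. If the limit along $r_i$ has rank three, then $\delta(r_i) \to 0$. Conversely, if $\delta(r_i) \to 0$, then $Y^*$ has a local cut point, so $Y$ is one-dimensional. We claim that for such a sequence and any fixed $T>1$,
\begin{align} \label{e:contract}
\delta(Tr_i) \leq 10\,T^{-\frac23}\delta(r_i) \quad \text{for large } i.
\end{align}

We work in the metric $g_i$. By (C4) there are smooth functions $f_i$ converging smoothly to the coordinate $r$ of (\ref{e:nil}) on $\{\frac12 \leq r \leq 2T\}$. Let $\Sigma_i$ be a level set of $f_i$ through a point of $S_{Tr_i}$. Projection along the gradient lines of $f_i$ maps $S_{r_i}$ onto $\Sigma_i$. By (\ref{e:nil}), its differential has norm at most $2T^{1/3}$ on a fixed neighborhood of $S_{r_i}$. So $d_i=\diam\Sigma_i$ is at most $2T^{1/3}\delta(r_i)$.

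Minimizing geodesics from $p$ converge to the radial direction, so the distance to $p$ increases at rate at least $\frac12$ along the gradient lines. On $\Sigma_i$ this distance is within $d_i$ of $T$. Hence every point of $S_{Tr_i}$ lies within $2d_i$ of $\Sigma_i$, and $\diam S_{Tr_i} \leq 5d_i$. This proves (\ref{e:contract}).

Take $T=1000$. By the claim, there is $\delta_0>0$ such that $\delta(Tr) \leq \frac1{10}\delta(r)$ whenever $r$ is large and $\delta(r) \leq \delta_0$. Since a limit of rank three exists, this applies to some $r$, and then $\delta(T^jr) \to 0$. So every blowdown limit has a local cut point in $Y^*$ and has rank three. In particular, far from $p$ all minimizing geodesics to $p$ from a given point leave in nearly the same direction. The distance function then has no critical points outside a compact set, and $M$ has finite topological type.
\end{proof}

\end{document}
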